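# A subspace theorem for values of E-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Schmidt's Subspace Theorem for linear forms whose coefficients are values at rational points of E-functions with rational Taylor coefficients. For arbitrary E-functions at algebraic points, we prove that a nonzero integer linear form of height $H$ in $n+1$ values is $\gg H^{1-9n/2-\varepsilon}$. This exponent depends neither on the differential equations nor on the number field. It follows that every transcendental E-value is an S-number, as conjectured by Fischler and Rivoal, and that every real irrational E-value has irrationality exponent at most $9/2$.

## 1. Introduction

In [Eu], Euler turns a three-term recurrence between integrals into the continued fractions

$$\log\frac{q+p}{q-p}=\cfrac{2p}{q-\cfrac{p^2}{3q-\cfrac{4p^2}{5q-\cdots}}},\qquad \arctan\frac pq=\cfrac{p}{q+\cfrac{p^2}{3q+\cfrac{4p^2}{5q+\cdots}}},$$

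and studies how closely their convergents approach the limit. The arithmetic question behind this is how well values of the classical transcendental functions can be approximated by rationals.

For these two fractions with $p/q$ rational, the irrationality exponent is now known to be 2 [O, LJZ, C2]. Much less is known about the inverse functions $e^\beta$ and $\tan\beta$ at algebraic $\beta$. The same is true of Euler's companion fractions $b+c/(b+1+c/(b+2+\cdots))$, with $b>0$ rational and $c>0$ algebraic. For these numbers the known general bounds grow with the degree of $\beta$ or $c$. They are all quotients of values of E-functions, and we treat that whole class.

An *E-function* is a series $\sum c_kz^k/k!$ with algebraic coefficients that satisfies a nonzero linear differential equation over $\overline{\mathbb Q}(z)$, and for which the conjugates of $c_k$ and the common denominator of $c_0,\dots,c_k$ are at most $C^{k+1}$ in absolute value. Let $\mathbf E$ be the ring of values of E-functions at algebraic points. Let $\mathbf E_{\mathbb Q}$ be the subring of values at rational points of E-functions in $\mathbb Q[[z]]$. In both cases the point may be taken to be 1. We write $|a|$ for the maximum norm.

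**Theorem A.** *Let $L_0,\dots,L_n$ be linearly independent linear forms in $n+1$ variables with coefficients in $\mathbf E_{\mathbb Q}$, and let $\varepsilon>0$. The nonzero $a\in\mathbb Z^{n+1}$ with*
$$|L_0(a)\cdots L_n(a)|\le|a|^{-\varepsilon}$$
*lie in finitely many proper subspaces of $\mathbb Q^{n+1}$.*

**Theorem B.** *Let $n\ge1$, $\xi_0,\dots,\xi_n\in\mathbf E$ and $\varepsilon>0$. There is $c>0$ such that every $a\in\mathbb Z^{n+1}$ with $\sum a_k\xi_k\ne0$ satisfies*
$$|a_0\xi_0+\dots+a_n\xi_n|\ge c\,|a|^{1-9n/2-\varepsilon}.$$

**Corollary 1.** *If $\xi_0,\dots,\xi_n\in\mathbf E_{\mathbb Q}$ are linearly independent over $\mathbb Q$, then for all nonzero $a\in\mathbb Z^{n+1}$,*
$$\Big|\sum a_k\xi_k\Big|\gg_{\xi,\varepsilon}\frac{|a|^{1-\varepsilon}}{\prod_k\max(1,|a_k|)}.$$

Let $\omega_n(\xi)$ be the supremum of the $\omega$ for which $0<|P(\xi)|<H(P)^{-\omega}$ has infinitely many solutions $P\in\mathbb Z[X]$ of degree at most $n$. The irrationality exponent is $\omega_1+1$. A transcendental $\xi$ is an *S-number* in Mahler's classification if $\omega_n(\xi)=O(n)$.

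**Corollary 2.** *Every $\xi$ in the fraction field of $\mathbf E$ satisfies $\omega_n(\xi)\le 9n/2-1$, and so is algebraic or an S-number. Every transcendental $\xi$ in the fraction field of $\mathbf E_{\mathbb Q}$ satisfies $\omega_n(\xi)=n$ for all $n$.*

**Corollary 3.** *Let $\beta\ne0$ be real algebraic, of any degree, and let $\varepsilon>0$. For all but finitely many pairs of coprime positive integers $p,q$, both $|\log(p/q)-\beta|$ and $|\arctan(p/q)-\beta|$ exceed $\max(p,q)^{-9/2-\varepsilon}$.*

### Previous results

*Rational coefficients.* Shidlovskii [Sh] obtained the optimal exponent for a linear form in all the components of a solution of a differential system. Baker [Ba] proved Corollary 1 for exponentials of rational numbers. Chudnovsky [C1] announced optimal measures for arbitrary E-functions over $\mathbb Q$, but his zero estimate has a gap (see [FR2]). Zudilin [Z] proved such measures under additional independence hypotheses. Fischler and Rivoal [FR2] proved unconditionally that irrational elements of $\mathbf E_{\mathbb Q}$ have irrationality exponent 2. This is the case $n=1$, $\xi_0=1$ of Corollary 1.

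*Algebraic coefficients.* For a system of order $N$ over a field of degree $d$, Fischler and Rivoal [FR1] proved Theorem B with $dN^d$ in place of $9n/2$. They deduced that E-values are not U-numbers, and conjectured that they are algebraic or S-numbers. This was known in special cases, such as $e^\beta$. See [AF, FR3] for further recent measures. For $\beta$ of degree $d$, Kappe [K] bounded the irrationality exponent of $e^\beta$ by $4d^2-2d$.

To my knowledge, Theorem A is the first subspace theorem for general E-functions over $\mathbb Q$, and Theorem B is the first general bound independent of $d$ and $N$.

Theorem B does not reach the conjectured irrationality exponent 2 [FR1, Conjecture 1]. Better bounds are known for some special numbers, for example 4 for $e^{\sqrt2}$ [FR2]. Our proofs are ineffective.

### Method

After a suitable rescaling of $z$, a truncated E-function has negligible height, while $z=1$ becomes a point of large height. This lets us replace Shidlovskii's lemma by an arithmetic zero estimate in the style of Roth's lemma (§3). We also adjoin the solutions of the dual differential system as variables. Differentiation along solutions is then defined over $\mathbb Q$, and the number field enters only through Siegel's lemma.

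The graded vanishing conditions come from Chudnovsky [C1]. Absorbing the degree by using many approximations is Roth's idea [R], used here in the filtration form of Faltings and Wüstholz [FW]. The auxiliary variables and the field of small sequences are suggested by the theory of moving targets [RV]. Weighted vanishing along solution curves also occurs in [O]. The geometry of numbers in §5 is Schmidt's [S].

## 2. The main proposition and two algebraic models

### 2.1. Statement

Consider a sequence of pairs $(a,w)$ with $a\in\mathbb Z^{n+1}\setminus\{0\}$, $|a|\le e^w$ and $w\to\infty$. We suppress its index.

Fix a nonprincipal ultrafilter on the index set. In the ultrapower of $\mathbb Q$, the sequences of logarithmic height $o(w)$ along the ultrafilter form a field $\mathcal K$. The homogeneous polynomials over $\mathcal K$ vanishing at $a$ generate a prime ideal $\mathfrak p\subset\mathcal K[x_0,\dots,x_n]$. The *dimension* $t$ of the sequence is the dimension of the projective variety defined by $\mathfrak p$.

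**Proposition 1.** *Suppose $t\ge1$.*

*(i) If $L$ is a linear form over $\mathbf E$ and $0<|L(a)|\le e^{(1-\nu)w}$ along the sequence, then $\nu\le9t/2$.*

*(ii) Suppose $t=n$. If $L_0,\dots,L_n$ are independent linear forms over $\mathbf E_{\mathbb Q}$ and $|L_j(a)|\le e^{(1-\nu_j)w}$ along the sequence, with all $\nu_j>0$, then the mean $\bar\nu$ of the $\nu_j$ is at most 1.*

The proof occupies §§2–4. In case (i) put $L_0=L$ and $\nu_0=\nu$. In case (ii) put $\nu=\max\nu_j$.

### 2.2. The differential system

We use the desingularization theorem of Beukers [Be], which rests on André's theory of E-operators, in the form [FR1, Proposition 2]:

> Let $f$ be a vector of E-functions in $\mathbb Q[[z]]$, linearly independent over $\mathbb C(z)$, satisfying a first-order linear system over $\mathbb Q(z)$. Then $f=MY$, where $M$ is a matrix over $\mathbb Q[z]$, $Y$ is a vector of E-functions in $\mathbb Q[[z]]$, and $Y'=AY$ with $A$ a matrix over $\mathbb Q[z,1/z]$.

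An E-function over a number field $F$ is an $F$-linear combination of E-functions in $\mathbb Q[[z]]$. Apply the theorem to each of these, together with a maximal independent initial segment of its derivatives, and take the direct sum. We obtain one system $Y'=AY$ as above, of some order $N$, such that
$$L_j(x)=\sum_k \mathbf l_{jk}Y(1)\,x_k$$
for row vectors $\mathbf l_{jk}\in F^N$. Here $F\subset\mathbb C$ is a number field, and $F=\mathbb Q$ in case (ii).

Let $\Phi$ be the matrix solution of $\Phi'=-\Phi A$ near 1 with $\Phi(1)=I$. Then, for some positive integer $C_0$,
$$\Phi(z)Y(z)=Y(1),\qquad C_0^k\,\Phi^{(k)}(1)\in M_N(\mathbb Z)\quad(k\ge0).\tag{1}$$

**Lemma 2.** *There are entries $y_1,\dots,y_g$ of $\Phi-I$ and a holomorphic germ $\theta\in\mathbb Q[[z-1]]$, with $\theta(1)=0$, such that:*

- *$z,y_1,\dots,y_g$ are algebraically independent;*
- *$R=\mathbb Q[z,y,\theta]$ is isomorphic to $\mathbb Q[z,y,T]/(G)$, where $G\in\mathbb Z[z,y,T]$ is absolutely irreducible, monic in $T$, and $G_T(1,0,0)\ne0$;*
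- *for some $\varphi\in R$ with $\varphi(1)=1$, the matrix $\Psi=\varphi\Phi$ has entries in $R$.*

*Proof.* Let $\mathcal T$ be the Zariski closure over $\mathbb Q$ of the graph of $\Phi$. On $z\neq0$, the vector field of the system preserves the ideal of $\mathcal T$. Its local flow therefore preserves the singular locus. The trajectory through $(1,I)$ is Zariski dense, so $(1,I)$ is a smooth point.

The function $z-1$ has a simple zero on the trajectory, so it is not in the square of the maximal ideal at $(1,I)$. Complete it to a regular system of parameters using entries $y_l$ of $\Phi-I$. Then $(z,y):\mathcal T\to\mathbb A^{1+g}$ is étale at $(1,I)$.

An étale map is locally standard étale [St, Tag 00UE]. Thus the local ring of $\mathcal T$ is a localization of $\mathbb Q[z,y,\theta]$, where $\theta$ satisfies a monic polynomial whose derivative at $\theta$ is a unit. This gives $\varphi$. Take the irreducible factor $G$ annihilating $\theta$, and translate and rescale $\theta$ so that $\theta(1)=0$ and $G$ is integral. Finally $R\otimes\mathbb C$ embeds in $\mathbb C[[z-1]]$, so $G$ is absolutely irreducible. ∎

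From now on we regard $R$ as the coordinate ring of the hypersurface $G=0$, with base point $(1,0,0)$. We write $y(z)$ for the original functions.

### 2.3. The approximating points

**Lemma 3.** *After passing to a subsequence, there are an integer $\Delta$ and, for each term, integer linear forms $u_0,\dots,u_t,v$ in $x$ and an absolutely irreducible form $\Gamma\in\mathbb Z[u,v]$ of degree $\Delta$, monic in $v$. All their coefficients are at most $e^{o(w)}$ in size. With $B=\mathbb Q[u,v]/(\Gamma)$ and $\gamma=\partial\Gamma/\partial v$, the following hold.*

*(a) $\Gamma(a)=0$, $\gamma(a)\ne0$ and $u_0(a)\ne0$.*

*(b) There are elements $x_0,\dots,x_n\in\gamma^{-1}B$, homogeneous of degree 1, with values $a_0,\dots,a_n$ at $a$, such that $\gamma x^\mu\in B$ for every monomial $x^\mu$. For some positive integer $d=e^{o(w)}$, the coordinates of $d^{|\mu|+1}\gamma x^\mu$ in the basis $u^\beta v^l$ $(l<\Delta)$ are integers of total size at most $e^{(|\mu|+1)o(w)}$, uniformly in $\mu$.*

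*(c) Put $\alpha=(u_1/u_0,\dots,u_t/u_0)(a)$. For every $J$ there is $c_J>0$ such that, for large $w$, no nonzero integer polynomial of degree at most $J$ with coefficients at most $e^{c_Jw}$ in size vanishes at $\alpha$.*

*If $t=n$, one may take $u=x$, $\Gamma=v$ and $B=\mathbb Q[x]$.*

*Proof.* Let $\mathcal S=\mathcal K[x]/\mathfrak p$. No nonzero homogeneous element of $\mathcal S$ vanishes at $a$. Choose a Noether normalization $\mathcal K[u]\subset\mathcal S$ and a primitive element $v$, all given by integer linear forms. Let $\Gamma$ be the minimal polynomial of $v$. Multiplying $v$ by a denominator of size $e^{o(w)}$ makes $\Gamma$ integral. This gives (a).

Each $x_k$ satisfies a monic homogeneous equation of degree $\Delta$ over $\mathcal K[u]$. Also $\gamma\mathcal S\subset\mathcal K[u,v]$, by the usual property of the different. The equations for the $x_k$, and the expressions for $\gamma x_k$ and for $\gamma x^\mu$ with all $\mu_k<\Delta$, are finitely many identities over $\mathcal K$. They hold termwise for almost all indices. Reducing an arbitrary monomial by the monic equations gives (b).

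Factors over $\mathbb Q$ of the termwise polynomials $\Gamma$ have height $o(w)$, and would give factors over $\mathcal K$. So almost all of them are irreducible over $\mathbb Q$. They have a smooth rational point, so they are absolutely irreducible.

If (c) failed along the ultrafilter for some $J$, then $u_0,\dots,u_t$ would be algebraically dependent in $\mathcal S$. A diagonal choice now gives a subsequence on which all the assertions hold in the ordinary sense. ∎

### 2.4. The rescaling

For each term put
$$\varpi=\prod_{p\le w}p^{1/(p-1)},\qquad \ell=\log\varpi,\qquad \Pi_k=\prod_{p\le w}p^{\lfloor k/(p-1)\rfloor},$$
with products over primes. Mertens' estimate gives $\ell=\log w+O(1)$. Moreover
$$k!\mid\Pi_k\ \ (k\le w),\qquad \Pi_k\Pi_{k'}\mid\Pi_{k+k'},\qquad 1\le\varpi^k/\Pi_k\le4^w,\tag{2}$$
and $\varpi^k/\Pi_k$ is an algebraic integer.

## 3. A Roth lemma along the solution curve

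Choose $m$ terms of the sequence, with data $w_i,\varpi_i,\ell_i,\alpha_i$. Attach to the $i$-th term a *block* of variables
$$z_i,\qquad y_i=(y_{i1},\dots,y_{ig}),\qquad u_i=(u_{i1},\dots,u_{it}).$$
Let $P\neq0$ be a polynomial over $\mathbb Q$ in these variables.

**Index.** Substitute
$$z_i=1+s_i,\qquad y_i=y(1+s_i)+\eta_i,\qquad u_i=\alpha_i+\chi_i.\tag{3}$$
Give $s_i$ weight $\ell_i$, and give the components of $\eta_i$ and $\chi_i$ weight $w_i$. Let $\operatorname{ind}P$ be the least weight of a monomial in the resulting series. The index is additive on products. For large $w_i$ we have $\ell_i\le w_i$, so differentiating with respect to a variable of block $i$ lowers the index by at most $w_i$.

**Height.** For a term of $P$ with coefficient $c$ and $z$-exponent $k$, write $\varpi^k=\prod\varpi_i^{k_i}$. Taking the sum and the maximum over all terms, put
$$\|P\|_\infty=\sum|c|\varpi^k,\qquad \|P\|_p=\max|c\,\varpi^k|_p,\qquad h_1(P)=\sum_{p\le\infty}\log\|P\|_p .$$
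Define $h(P)$ in the same way, replacing $\|P\|_\infty$ by the Mahler measure of $P$ after the substitution $z_i\mapsto\varpi_iz_i$.

By the product formula, both heights are unchanged on multiplying $P$ by a nonzero rational or by a monomial. By Gauss's lemma and the standard properties of Mahler measure, $h$ is additive on products, and
$$0\le h(P)\le h_1(P)\le h(P)+\sum_X\deg_XP,\qquad h(z_i-1)=\ell_i,\tag{4}$$
where $X$ runs over all the variables.

**Size.** Put $\operatorname{wt}(z_i)=\ell_i$, and $\operatorname{wt}(X)=w_i$ for the other variables of block $i$. For $\Omega\ge1$ define
$$S(P)=\sum_X\operatorname{wt}(X)\deg_XP+\Omega\,h(P).$$
This is also additive on products.

**Proposition 4.** *Fix $m$ and $0<\kappa\le1$. There is $\Omega$ such that, if $w_1$ and all the ratios $\ell_{i+1}/w_i$ are sufficiently large, every nonconstant $P$ satisfies $\operatorname{ind}P<\kappa S(P)$.*

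*Proof.* We may assume $w_i\ge\ell_i\ge\Omega$. Then (4) gives $\Omega h_1(P)\le S(P)$. Call a nonconstant $P$ *$\kappa$-singular* if $\operatorname{ind}P\ge\kappa S(P)$. By additivity, such a polynomial has a $\kappa$-singular irreducible factor.

*Step 1: eliminating a variable.* Let $P$ be irreducible and $\kappa$-singular, of size $S$. Suppose it involves a variable $X'$ of a block $i$ with $w_i\le\kappa S/2$. We construct a $(\kappa^2/80)$-singular polynomial in fewer variables.

The derivative $P'=\partial P/\partial X'$ is nonzero and coprime to $P$. It satisfies
$$\operatorname{ind}P'\ge\kappa S/2,\qquad \Omega h_1(P')\le\Omega\big(h_1(P)+\log\deg_{X'}P\big)\le2S.$$
Choose a variable $X$ occurring in $P$, taking a $y$-variable if one occurs. Put $e=\deg_XP$, so that $e\operatorname{wt}(X)\le S$. Let $P_1$ be the Sylvester determinant of $P$ and $P'$ with respect to $X$, with both formal degrees equal to $e$. It is nonzero. Bounding each local norm of the determinant by the product of the row norms gives
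$$S(P_1)\le 2eS+\Omega e\big(h_1(P)+h_1(P')\big)\le5eS.$$

By the choice of $X$, substitution (3) translates $X$ to a local variable $\tilde X$ that does not enter the other variables of $P$. Resultants are invariant under translation, so we may compute $P_1$ with respect to $\tilde X$. In the Sylvester matrix, entries in the column of $\tilde X^k$ have index at least $\kappa S/2-k\operatorname{wt}(X)$. This is at least $\kappa S/4$ for $0\le k\le\kappa e/4$. All other entries have nonnegative index. Hence
$$\operatorname{ind}P_1\ge\kappa^2eS/16\ge(\kappa^2/80)\,S(P_1).$$
The index is positive, so $P_1$ is nonconstant.

*Step 2: reduction to one block.* Suppose a $\kappa$-singular polynomial exists. Factor and eliminate for as long as possible. The number of steps is bounded by the number of variables. We reach an irreducible $\kappa_*$-singular $P$, where $\kappa_*>0$ depends only on $\kappa,m,g,t$, such that $S(P)<Jw_i$ for every block $i$ occurring in $P$. Here $J=\lceil2/\kappa_*\rceil$.

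If two blocks $i<i'$ occurred, we would have $\ell_{i'}\le S(P)<Jw_i$, which is excluded. So only one block occurs, and we drop its subscript.

If $P$ involves only $z$, it is a multiple of $z-1$. Its index is then $\ell$ and its size is at least $\Omega\ell$, which is impossible for $\Omega>1/\kappa_*$. Therefore
$$w\le S(P)<Jw,\qquad \deg_{y,u}P<J,\qquad h_1(P)\le Jw/\Omega .$$
Also $P(z,y(z),\alpha)$ vanishes at $z=1$ to order at least $T=\kappa_*w/\ell$.

*Step 3: bounded degree.* Implied constants in this step depend only on $J$, $t$ and the differential system.

Regard $P$ as a polynomial in $z,y$. Each nonzero coefficient is proportional to an integer polynomial in $u$ of logarithmic height at most $h_1(P)$. If $J/\Omega<c_J$, Lemma 3(c) gives $P(z,y,\alpha)\ne0$.

Now regard $P$ as a polynomial in $u$. Choose a maximal linearly independent family $f_1,\dots,f_\rho\in\mathbb Q[z,y]$ among its coefficients, so $\rho=O(1)$. The functions $f_j(z,y(z))$ are linearly independent by Lemma 2. A nontrivial combination of them vanishes to order at least $T$ at 1. Their Wronskian $W$ is therefore nonzero and has order at least $T-O(1)$ at 1.

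Let $\mathbf m$ be the column of all monomials of degree at most $\rho J$ in the entries of $\Phi$. Then $\mathbf m'=\mathsf B\mathbf m$ for a matrix $\mathsf B$ over $\mathbb Q[z,1/z]$. Expanding the Wronskian gives $W=p_0\mathbf m$ for a row $p_0$ over $\mathbb Q[z,1/z]$. Put $p_{k+1}=p_k'+p_k\mathsf B$, so that $W^{(k)}=p_k\mathbf m$.

Let $r$ be maximal such that $p_0,\dots,p_{r-1}$ are independent over $\mathbb Q(z)$, and let $\mathsf P$ be the matrix with these rows. Its row space is stable under $p\mapsto p'+p\mathsf B$. Choose an $r\times r$ submatrix $\mathsf P_0$ whose determinant has least order at 1. By Cramer's rule, $\mathsf C=\mathsf P_0^{-1}\mathsf P$ is regular at 1, and it contains an identity submatrix.

Stability gives $\mathsf C'+\mathsf C\mathsf B=\mathsf D\mathsf C$ for some matrix $\mathsf D$. This $\mathsf D$ is a submatrix of the left side, so it is regular at 1. The vector $\psi=\mathsf C\mathbf m$ satisfies
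$$\psi'=\mathsf D\psi,\qquad \mathsf P_0\psi=(W,\dots,W^{(r-1)})^{\mathsf T}.$$
The second equation shows $\psi\ne0$, and the first then shows $\psi(1)\ne0$. Multiplying the second by the adjugate of $\mathsf P_0$, we get
$$\operatorname{ord}_{z=1}\det\mathsf P_0\ge T-O(1).$$

The Laurent polynomial $\det\mathsf P_0$ is obtained by evaluating one of finitely many homogeneous polynomials over $\mathbb Q[z,1/z]$. Its arguments are the coefficients of $P$ in $\mathbb Q[z]$ and their derivatives of bounded order. Since $\deg_zP\le Jw$, differentiation and multiplication by $z^{\pm1}$ increase the local norms by factors whose product is $e^{O(\ell)}$. Thus $h(\det\mathsf P_0)=O(h_1(P)+\ell)$.

On the other hand, (4) gives $h(\det\mathsf P_0)\ge(T-O(1))\ell$. Hence
$$\kappa_*w=O(w/\Omega+\ell).$$
This is false when $\Omega$ and $w$ are large. ∎

## 4. Proof of Proposition 1

Suppose that $\nu>9t/2$ in case (i), or that $\bar\nu>1$ in case (ii). We choose parameters in the order
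$$\varepsilon,\ N_1,\ m,\ \sigma;\qquad \Omega;\qquad w_1,\dots,w_m;\qquad H .$$
Constants $C$ and implied constants are independent of $\sigma$, $\Omega$, the chosen terms and $H$. We write $o(H)$ for a quantity that is an arbitrarily small multiple of $H$ once $w_1$ is large and $H$ is large in terms of $w_m$.

### 4.1. Generators

Fix one term $(a,w)$ and put
$$D=\lceil H/w\rceil,\qquad K=H/\ell,\qquad q=\lceil(\nu+1)w/\log w\rceil .$$
Let $Y_q$ be the Taylor polynomial of $Y$ at 0 of degree less than $q$. For large $w$, Stirling's formula gives $|Y-Y_q|\le e^{-\nu w}$ on $|z|\le2$. Define
$$\Lambda_j=\sum_k\mathbf l_{jk}\,\Psi\,Y_q(z)\,x_k\ \in\ F\otimes R\otimes\gamma^{-1}B .$$

The algebra $F\otimes R\otimes B$ is free over $F[z]$. A basis consists of the *monomials* $y^\beta\theta^ju^\mu v^l$ with $j<\deg_TG$ and $l<\Delta$.

Give $z$ degree 0, each $y_l$ degree 1, and $\theta$ a fixed degree so large that the leading power of $T$ has maximal degree in $G$. The resulting *$R$-degree* is subadditive. Let the integer $d_0$ bound the $R$-degrees of the entries of $\Psi$.

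Let $\mathcal A(E,D')$ be the $F[z]$-span of the monomials of $R$-degree at most $E$ and of degree exactly $D'$ in $(u,v)$. Its rank is the product of a function asymptotic to $c_1E^g$ and a function asymptotic to $c_2D'^{\,t}$, with $c_1,c_2>0$. For an integer $N_1>d_0$ put
$$\mathcal A=\mathcal A(N_1D,D),\qquad \mathfrak r=\operatorname{rank}\mathcal A,\qquad E'=(N_1-d_0)D .$$

For a multi-index $e$ write $\Lambda^e=\prod\Lambda_j^{e_j}$ and $\langle e\rangle=\sum\nu_je_j$. The following elements of $\mathcal A$ are called *generators*:

- $z^k\Pi_k^{-1}Q$, where $Q$ is a monomial of $\mathcal A$. Its *order* is $k/K$.
- $z^k\Pi_k^{-1}\gamma\Lambda^eQ$, where $Q$ is a monomial of $\mathcal A(E',D-|e|-\Delta+1)$. Its *order* is $k/K+\langle e\rangle/D$.

Let $I^\tau$ be the $F$-span of the generators of order at least $\tau$. It is an $F[z]$-submodule containing $z^{\lceil\tau K\rceil}\mathcal A$.

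**Lemma 5.** *Let $\varepsilon>0$. If $N_1$, $w$ and $H$ are successively large enough, then*
$$\frac{\dim_F\mathcal A/I^\tau}{K\mathfrak r}\le\begin{cases}t\tau^2/(2\nu)+\varepsilon&\text{in case (i), for }0\le\tau\le\nu,\\[2pt] \nu-\bar\nu+\varepsilon&\text{in case (ii), for }\tau=\nu.\end{cases}$$

*Proof.* Let $\Theta=\Lambda_0$ in case (i), and let $\Theta$ be the determinant of the linear forms $\Lambda_j$ in case (ii). Let $B'$ be the field $F\otimes\operatorname{Frac}B$, and let $\operatorname{ord}$ be the $z$-adic order on $R\otimes B'$. We first show that
$$\operatorname{ord}(\Theta f)\le\operatorname{ord}f+c\qquad(f\in R\otimes B'),\tag{5}$$
for an integer $c$ independent of the term.

Define $\Theta_\infty$ like $\Theta$, but with $Y$ in place of $Y_q$ and with indeterminates $x_k$. Its norm with respect to $\theta$ is a fixed element of $F[x,y][[z]]$, entire in $z$. Its coefficients of $z^ky^\beta$ generate an ideal of $F[x]$. Choose $c$ so that those with $k\le c$ already generate it.

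At $x=a$, the function $\Theta_\infty$ is holomorphic on the irreducible complex hypersurface $G=0$. Its value at the base point is $L(a)$ or $\det(L_j)$, which is nonzero. So its norm is not identically zero, and some coefficient with $k\le c$ is nonzero at $a$. That coefficient is nonzero in $B'$, and truncation does not change it once $q>c$.

Thus the norm of $\Theta$ is an element of $B'[z,y]$ of order at most $c$. It is a multiple of $\Theta$, and $R\otimes B'$ is free over $B'[z,y]$. This proves (5).

For $0\le k<\tau K$ put $\tau_k=\tau-k/K$, and define
$$M_k=\begin{cases}\gamma\Lambda_0^e\,\mathcal A(E',D-e-\Delta+1),\quad e=\lceil\tau_kD/\nu\rceil,&\text{in case (i)},\\[4pt] \sum_{|e|=D,\ \langle e\rangle\ge\tau_kD}\Lambda^e\mathcal A(E',0)&\text{in case (ii)}.\end{cases}$$
Then $z^kM_k\subset I^\tau$.

Suppose an element $\sum\gamma\Lambda^ef_e$ of $M_k$ has $z$-adic order at least $j$. Then every $f_e$ has $z$-adic order at least $j-cD$. In case (i) this follows directly from (5). In case (ii), substitute for $x$ its image under the adjugate matrix of the $\Lambda_j$. This turns the element into $\Theta^D\sum x^ef_e$, and (5) applies again. In particular, the sum defining $M_k$ is direct.

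We may compute $\dim\mathcal A/I^\tau$ after localizing $F[z]$ at $(z)$. There the saturation $\overline M_k$ of $M_k$ satisfies $z^{cD}\overline M_k\subset M_k$. So the part of $I^\tau$ in the layer $z^{k+cD}\mathcal A/z^{k+cD+1}\mathcal A$ has codimension at most $\mathfrak r-\operatorname{rank}M_k$. Therefore
$$\dim\mathcal A/I^\tau\le cD\mathfrak r+\sum_{k<\tau K}(\mathfrak r-\operatorname{rank}M_k).$$
The first term is negligible, since $D/K\sim\ell/w$. Using $E'$ in place of $N_1D$ multiplies ranks by a factor tending to $(1-d_0/N_1)^g$, which is close to 1 for large $N_1$.

Apart from that factor, in case (i) the ratio $\operatorname{rank}M_k/\mathfrak r$ is
$$(1-\tau_k/\nu)^t+O(1/D)\ge1-t\tau_k/\nu+O(1/D).$$
Summing over $k$ gives the first bound.

In case (ii), a given $e$ is omitted from $M_k$ for at most $K(\nu-\langle e\rangle/D)+1$ values of $k$. By symmetry, the mean of $\langle e\rangle/D$ over $|e|=D$ is $\bar\nu$. This gives the second bound. ∎

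### 4.2. Many polynomials of high order

Take $m$ terms of the sequence, with the same $H$. For $\lambda>0$, let $V_i\subset\mathcal A_i$ be the $\mathbb Q$-span of the $z^kQ$ with $k<\lambda K_i$ and $Q$ a monomial. Put $V=V_1\otimes\dots\otimes V_m$.

We claim that $\lambda$, $m$ and $\delta>0$ can be fixed so that the space
$$U=V\cap\sum_{\substack{0\le\tau_i\le\nu\\ \tau_1+\dots+\tau_m\ge m(1+\lambda+\delta)}}\ \bigotimes_{i=1}^m\big(FV_i\cap I_i^{\tau_i}\big)$$
satisfies
$$\dim_{\mathbb Q}U\gg\dim_{\mathbb Q}V.\tag{6}$$

*Case (ii).* Take $m=1$, $\lambda=\nu-\bar\nu+2\varepsilon$ and $\delta=\bar\nu-1-2\varepsilon$, with $\varepsilon$ so small that $\delta>0$. Then $1+\lambda+\delta=\nu$. Since $F=\mathbb Q$, Lemma 5 gives $\dim U\ge\varepsilon K\mathfrak r$.

*Case (i).* Take $\lambda=2\nu/(9t)>1$ and $\delta=\lambda-1-4\varepsilon>0$. Note that $3\lambda\le\nu$. Choose a basis of $FV_i$ adapted to the filtration $FV_i\cap I_i^\tau$. Assign to each basis vector the largest $\tau\le3\lambda$ for which it lies in $I_i^\tau$. By Lemma 5, the mean of these values is at least
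$$\int_0^{3\lambda}\Big(1-\frac{t\tau^2/(2\nu)+\varepsilon}{\lambda}\Big)d\tau=2\lambda-3\varepsilon .$$

Consider the tensor products of these basis vectors. By Chebyshev's inequality, the proportion whose values sum to less than $m(2\lambda-4\varepsilon)=m(1+\lambda+\delta)$ is at most $9\lambda^2/(m\varepsilon^2)$. Choose $m$ so that this is at most $1/(2[F:\mathbb Q])$. Each $F$-linear condition imposes at most $[F:\mathbb Q]$ rational conditions, so $\dim U\ge\frac12\dim V$.

### 4.3. A polynomial of small height

For $f=\sum c_{k,Q}z^kQ$ in $F\otimes R\otimes B$, put
$$\|f\|=\sum\overline{|c_{k,Q}|}\,\varpi^k,$$
where $\overline{|c|}$ is the largest modulus of a conjugate of $c$. Call $f$ *integral* if all the $\Pi_kc_{k,Q}$ are algebraic integers. We use the analogous notions on tensor products.

By (2) and the integrality of $G$ and $\Gamma$, products of integral elements are integral. The bounds on the coefficients of $G$ and $\Gamma$ give $\|ff'\|\le e^{o(w)}\|f\|\,\|f'\|$.

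The entries of $Y_q$ become integral after multiplication by an integer of size $e^{O(q)}=e^{o(w)}$, because $k!\mid\Pi_k$ for $k<q$. Since $\varpi/q\asymp\log w$, their norms are at most
$$\sum_{k<q}\frac{C^{k+1}\varpi^k}{k!}\le C(\varpi/q)^qe^{Cq}=e^{o(w)}.$$
Combining this with Lemma 3(b) and (2), we find:

> After multiplication by one positive integer of size $e^{o(H)}$, all generators are integral and have norm at most $e^{o(H)}$.

Only generators of $z$-degree $O(K)$ are needed to express an element of $FV_i\cap I_i^\tau$ when $\tau\le\nu$. Indeed, in any expression keep the generators with $k<\nu K$. Their degrees are at most $\nu K+O(qD)=O(K)$. The remainder has degree $O(K)$ and is divisible by $z^{\lceil\nu K\rceil}$, so it can be expanded in generators of the first kind.

Consider all tensor products of these scaled generators, of degrees $O(K_i)$, whose orders sum to at least $m(1+\lambda+\delta)$. Multiply them by the elements of an integral basis of $F$ containing 1. Select from the resulting family a $\mathbb Q$-basis $b_1,\dots,b_M$ of its span. This span contains $U$, and $M=O(\dim V)$.

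The condition $\sum n_jb_j\in V$ is a linear system in the $n_j$ with integer coefficients of size at most $e^{o(H)}$. By (6), its solution space has dimension $\gg M$. Since $M$ is polynomially bounded in $H$, Siegel's lemma gives a nonzero integer solution with $|n_j|\le e^{o(H)}$. We obtain
$$0\ne P=\sum n_jb_j\in V,\qquad P\text{ integral},\qquad \|P\|\le e^{o(H)}.\tag{7}$$

### 4.4. The polynomial has large index

In each block substitute
$$z=1+s,\qquad y=y(1+s)+\eta,\qquad u_0=u_0(a),\qquad u_j=u_j(a)+\chi_j\quad(1\le j\le t).$$
Expand $\theta$ and $v$ by the implicit function theorem, with initial values $0$ and $v(a)$. Then $P$ becomes a power series over $\mathbb Q$. Define its index with the weights of §3.

Suppose this index is at most $\sigma H$. Let $\zeta\ne0$ be the coefficient of a monomial of least weight.

*Upper bound.* Work on the polydisc $|s|\le e^{-\ell}$, $|\eta|,|\chi|\le e^{-Cw}$ in each block, with $C$ large. The polynomial $\Gamma$, centred at $a$, has coefficients at most $e^{O(w)}$, and $|\gamma(a)|\ge1$. By Rouché's theorem, $v$ and the $x_k$ are holomorphic on the polydisc, and they differ from their central values by at most $e^{O(w)}|\chi|\le e^{-\nu w}$. Also $|z|\le2$ and $|y|,|\theta|\le1$ there.

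At $\eta=0$ we have $\Psi Y=\varphi(z)Y(1)$, by (1). Hence on the polydisc
$$\Lambda_j=\varphi(z)L_j(a)+O(e^{(1-\nu)w})=O(e^{(1-\nu_j)w}).$$
By (2), a generator of order $\tau$ and $z$-degree $O(K)$ is therefore at most $e^{(1-\tau)H+o(H)}$ in modulus. So $|P|\le e^{-m(\lambda+\delta)H+o(H)}$, and Cauchy's inequality gives
$$\log|\zeta|\le-m(\lambda+\delta)H+O(\sigma H)+o(H).\tag{8}$$

*Lower bound.* Replace $y(1+s)$ by its Taylor polynomial of degree $\lfloor w\rfloor$. This changes $\eta$ by a series of weight greater than $w$, so it does not change $\zeta$.

We use the following elementary fact. Let $f(X,T)$ be an integer polynomial with $f(0,T_0)=0$, where $T_0\in\mathbb Z$, and let $b=f_T(0,T_0)\ne0$. Then the implicit function satisfies $T(b^2X)\in\mathbb Z[[X]]$. To see this, put $T=T_0+bT'$, divide the equation by $b^2$, and solve recursively for $T'$.

Put $C_1=C_0G_T(1,0,0)^2$, and rescale
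$$s\mapsto C_1\varpi s,\qquad \eta\mapsto C_1\eta,\qquad \chi\mapsto\gamma(a)^2\chi .$$
By (1), (2) and the fact just stated, $z,y,\theta,u,v$ become series with algebraic integer coefficients. The rescaling multiplies $\zeta$ by a factor of modulus at most $e^{O(\sigma H)}$.

The coefficients of $P$ have the common denominator $\prod_i\Pi_{i,\lfloor\lambda K_i\rfloor}\le e^{m\lambda H}$. After multiplying by it, the rescaled $\zeta$ is a nonzero algebraic integer. It has a rational power, so its modulus is at least 1. Thus
$$\log|\zeta|\ge-m\lambda H-O(\sigma H).\tag{9}$$

For a sufficiently small fixed $\sigma>0$, (8) and (9) are incompatible. Hence $\operatorname{ind}P>\sigma H$.

### 4.5. The contradiction

The ring $\bigotimes_i(R\otimes B_i)$ is a domain, because $G$ and the $\Gamma_i$ are absolutely irreducible. It is free of bounded rank over the polynomial ring in the $z_i,y_i,u_{i0},\dots,u_{it}$. Let $P^*$ be the norm of $P$ to that ring.

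Then $P^*$ is nonzero and homogeneous in each $(u_{i0},\dots,u_{it})$. It is a multiple of $P$, so its index exceeds $\sigma H$. Set $u_{i0}=1$. By homogeneity this only rescales the series and the variables $\chi_i$, so we obtain a polynomial as in §3 with the same index.

Its degree is $O(K_i)$ in $z_i$ and $O(D_i)$ in the other variables of block $i$. By (7) it is integral and has norm at most $e^{o(H)}$, so $h(P^*)=o(H)$. Therefore
$$S(P^*)\le CH+\Omega\cdot o(H).$$
Choose $\Omega$ from Proposition 4 for $\kappa=\min(1,\sigma/(C+1))$. Then choose the $m$ terms sufficiently large and separated, and finally take $H$ large. We get $\operatorname{ind}P^*>\kappa S(P^*)$, contradicting Proposition 4. This proves Proposition 1. ∎

## 5. Proofs of the theorems

### Proof of Theorem B

Let $L=\sum\xi_kx_k$ and $\nu>9n/2$. It suffices to show that $0<|L(a)|\le|a|^{1-\nu}$ has finitely many integer solutions.

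Dividing a solution by the gcd of its coordinates gives a solution. Only finitely many multiples of a given vector are solutions. So if there are infinitely many solutions, there is an infinite sequence of primitive ones. Put $w=\log|a|$.

If this sequence had dimension 0, the ratios of the coordinates of $a$ would be roots of polynomials of bounded degree and height $o(w)$. Then $a$ would have height $o(w)$, contradicting primitivity. So $1\le t\le n$, and Proposition 1(i) gives $\nu\le9n/2$, a contradiction. ∎

### Short hyperplanes

Let $L_1,\dots,L_d$ be independent linear forms in $d\ge2$ variables over $\mathbf E_{\mathbb Q}$. For $c\in\mathbb R^d$ with $\sum c_j=0$, put
$$\|x\|_{c,w}=\max_j|L_j(x)|e^{-c_jw}.$$

**Lemma 6.** *Fix $\delta>0$. Consider a sequence of triples $(c,w,W)$ with $|c|\le1$ and $w\to\infty$, where $W$ is a hyperplane spanned by integer vectors $g_1,\dots,g_{d-1}$ satisfying $\|g_l\|_{c,w}\le e^{-\delta w}$. Then $W$ is constant on a subsequence.*

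*Proof.* Passing to a subsequence and halving $\delta$, we may replace $c$ by its limit. Let $b$ be a primitive integer normal vector of $W$.

Suppose first that $\liminf\log|b|/w>0$. Put $n_J=\binom{J+d-1}{J}$. There are $O_J(e^{\delta w/4})$ integer forms of degree $J$ with coefficients at most $e^{\delta w/(4n_J)}$. Any one that does not vanish identically on $W$ vanishes at a proportion $O_J(e^{-\delta w/2})$ of the points
$$a=\sum k_lg_l,\qquad k_l\in\mathbb Z,\quad 1\le k_l\le e^{\delta w/2}.$$
So we can choose $a$ avoiding all these forms, for all $J$ up to a bound tending slowly to infinity.

A nonzero form over $\mathcal K$ vanishing at $a$ would then vanish on $W$ for almost all indices. It would be divisible by $b\cdot x$, forcing $\log|b|=o(w)$. Hence the sequence $(a,w)$ has dimension $d-1$. For large $w$ we have $|L_j(a)|\le e^{(c_j-\delta/4)w}$ and $|a|\le e^w$. This contradicts Proposition 1(ii) with $\nu_j=1-c_j+\delta/4$.

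Thus $\log|b|=o(w)$ on a subsequence. Define the dual forms by
$$b\cdot x=\sum_j\hat L_j(b)L_j(x).$$
Their coefficients lie in $\det(L_j)^{-1}\mathbf E_{\mathbb Q}$. The vector $g_1\wedge\dots\wedge g_{d-1}$ is a nonzero integer multiple of $b$, so
$$|\hat L_j(b)|\ll\big|\det(L_k(g_l))_{k\ne j,\ l}\big|\ll e^{-c_jw}.$$
By Theorem B, a nonzero $\hat L_j(b)$ is at least $e^{-o(w)}$ in modulus. Hence, for large $w$, we have $\hat L_j(b)=0$ whenever $c_j>0$.

Fix one such normal vector $b_0$. For later terms,
$$|b_0\cdot g_l|\ll\max_{c_j\le0}|L_j(g_l)|\le e^{-\delta w}.$$
These integers are eventually zero, so $W=b_0^\perp$. ∎

### Proof of Theorem A

Write $d=n+1$ and number the forms $L_1,\dots,L_d$. The case $d=1$ is trivial. We use three facts from the geometry of numbers [S, Chapter IV, §§1, 3, 7]. Let $\mu_1\le\dots\le\mu_d$ be the successive minima of $\|\cdot\|_{c,w}$ on $\mathbb Z^d$, attained at independent vectors $g_1,\dots,g_d$. Implied constants depend only on the forms.

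- **Minkowski.** $\mu_1\cdots\mu_d\asymp1$.
- **Mahler.** On an exterior power, use the forms $\bigwedge_{j\in I}L_j$ with weights $\sum_{j\in I}c_j$. The successive minima are comparable to the products $\prod_{j\in I}\mu_j$, arranged in increasing order. The vector $\bigwedge_{j\in I}g_j$ has norm $\ll\prod_{j\in I}\mu_j$.
- **Davenport.** Suppose $\rho_1\ge\dots\ge\rho_d>0$, $\prod\rho_j=1$, and $\rho_j\mu_j$ is nondecreasing. Multiplying the weighted forms by a suitable permutation of the $\rho_j$ gives a norm with successive minima $\asymp\rho_j\mu_j$. Integer vectors outside the span of $g_1,\dots,g_{j-1}$ have new norm $\gg\rho_j\mu_j$.

Suppose the theorem fails. There is then a sequence of solutions $a$ with only finitely many terms in each proper rational subspace. In particular $|a|\to\infty$, and we may assume all $L_j(a)\ne0$. By Theorem B, $\log|L_j(a)|=O(\log|a|)$. Put $w=\log|a|$, and define a bounded vector $c$ by
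$$c_jw=\log|L_j(a)|-\frac1d\sum_k\log|L_k(a)| .$$
Then $\|a\|_{c,w}\le e^{-\varepsilon w/d}$. Also $\mu_d\gg1$, and all $\log\mu_j$ are $O(w)$.

On a subsequence there are therefore a fixed $k<d$ and $\varepsilon'>0$ with
$$a\in\operatorname{span}(g_1,\dots,g_k),\qquad \mu_{k+1}/\mu_k\ge e^{\varepsilon'w}.$$

Pass to the $(d-k)$-th exterior power, of dimension $d'$. Its forms again have coefficients in $\mathbf E_{\mathbb Q}$. By Mahler's theorem, its minima satisfy $\mu'_{d'}/\mu'_{d'-1}\gg e^{\varepsilon'w}$. For large $w$, its first $d'-1$ minimal vectors span the hyperplane
$$W=\{\omega:\ \omega\wedge g_1\wedge\dots\wedge g_k=0\}.$$

Apply Davenport's lemma with $\rho_j=\rho/\mu'_j$ for $j<d'$ and $\rho_{d'}=\rho/\mu'_{d'-1}$, choosing $\rho$ so that the product is 1. Then
$$\rho^{d'}\asymp\mu'_{d'-1}/\mu'_{d'}\ll e^{-\varepsilon'w}.$$
The first $d'-1$ new minima are $\asymp\rho$, while integer vectors outside $W$ have new norm $\gg\rho e^{\varepsilon'w}$. So $W$ is spanned by integer vectors of new norm $\ll e^{-\varepsilon'w/d'}$.

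The new weights are bounded and sum to zero. After multiplying $w$ by a constant, Lemma 6 applies, and $W$ is constant on a subsequence. But $W$ determines $\operatorname{span}(g_1,\dots,g_k)$. Infinitely many of the $a$ therefore lie in one proper subspace, a contradiction. ∎

### Proofs of the corollaries

*Corollary 1.* We use induction on $n$, the case $n=0$ being trivial. Let $L=\sum\xi_kx_k$. Consider the $a$ with $|a|=|a_j|$ and
$$|L(a)|\prod_k\max(1,|a_k|)<|a|^{1-\varepsilon}.$$
By Theorem A, applied to $L$ and the $x_k$ with $k\ne j$, they lie in finitely many rational hyperplanes $b\cdot a=0$. On such a hyperplane choose $l$ with $b_l\neq0$. Then
$$L(a)=\sum_{k\ne l}a_k(\xi_k-b_k\xi_l/b_l),\qquad |a|\asymp\max_{k\ne l}|a_k|.$$
The new coefficients lie in $\mathbf E_{\mathbb Q}$ and are linearly independent, so the induction hypothesis applies.

*Corollary 2.* Write $\xi=\xi'/\xi''$, and apply Theorem B or Corollary 1 to the numbers $\xi'^{\,k}\xi''^{\,n-k}$ for $0\le k\le n$. The lower bound $\omega_n(\xi)\ge n$ for real transcendental $\xi$ is Dirichlet's.

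*Corollary 3.* The numbers $e^\beta$ and $\tan\beta=\sin\beta/\cos\beta$ lie in the fraction field of $\mathbf E$. They are irrational by Lindemann's theorem. By Corollary 2, their irrationality exponents are at most $9/2$. The mean value theorem transfers this to the stated inequalities. ∎
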